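# Patching Poincaré Series and a Sheaf on the Emerton–Gee Stack for Unramified GL₂

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $p\ge5$ and let $K/\mathbf Q_p$ be unramified. We construct, by an explicit local formula, a $\mathrm{GL}_2(K)$-equivariant pro-coherent sheaf $L_\infty$ on the rank two Emerton–Gee stack with fixed determinant. It gives an exact functor from representations of $\mathrm{GL}_2(\mathcal O_K)$ to coherent sheaves, and it pulls back to the patched completed homology of Hilbert modular varieties, as predicted by Emerton–Gee–Hellmann. No genericity is assumed at $p$. The proof patches coherent cohomology with Witt vector coefficients. It rests on a proof that the normalized integral models of Hilbert modular varieties are perfectoid at infinite level.

## 1. Introduction

Following an idea of Emerton, Bao [Bao] uses $q$-expansions to identify the patched coherent cohomology of modular curves with a local object, the ring $R(k)[\alpha_p]$. Our goal is to show that $q$-expansions determine much more: the whole patched completed cohomology of Hilbert modular varieties, by a formula that makes sense over the entire Emerton–Gee stack.

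Fix $p\ge5$ and an unramified extension $K/\mathbf Q_p$ of degree $d$. Let $E/\mathbf Q_p$ be a large finite extension, with integers $\mathcal O$, uniformizer $\varpi$ and residue field $\mathbf F$. Put $G=\mathrm{GL}_2(K)$, $G_0=\mathrm{GL}_2(\mathcal O_K)$, and $G_n=1+p^nM_2(\mathcal O_K)$ for $n\ge1$.

Fix a character $\psi:K^\times\to\mathcal O^\times$ of finite order prime to $p$. Let $\mathcal X$ be the stack of rank two étale $(\varphi,\Gamma)$-modules for $K$ with determinant $\psi\chi_{\rm cyc}^{-1}$ [EG]. Every determinant has this form after twisting.

Our global statements use the following assumption. It places no condition on $\bar\rho|_{G_K}$ beyond its determinant.

**Assumption 1.0.1.** The field $F$ is totally real, $p$ is inert in $F$, and $F_p=K$. The representation $\bar\rho:G_F\to\mathrm{GL}_2(\mathbf F)$ is modular, and the Teichmüller lift $\psi_F$ of $\bar\chi_{\rm cyc}\det\bar\rho$ restricts to $\psi$. Moreover:

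1. $\bar\rho|_{G_{F(\zeta_p)}}$ is absolutely irreducible, and if $p=5$ its projective image is not $\mathrm{PSL}_2(\mathbf F_5)$;
2. the tensor induction $\bar V$ of $\bar\rho$ to $G_{\mathbf Q}$ is absolutely irreducible;
3. for each $v\nmid p$, either $\bar\rho^{I_v}\ne0$ or $\bar\rho|_{I_v}$ is absolutely irreducible;
4. some prime $\ell\not\equiv0,1\pmod p$ splits completely in $F$, and at every $v\mid\ell$ the representation $\bar\rho$ is unramified, with ratio of Frobenius eigenvalues outside $\{1,\ell^{\pm1}\}$.

### 1.1. Main Theorems

Emerton, Gee and Hellmann [EGH, §6.1] conjecture that the $p$-adic local Langlands correspondence is given by a pro-coherent sheaf $L_\infty$ on $\mathcal X$ with an action of $G$. Its restrictions to versal rings should be patched modules of the kind built in [CEG+]. For $K=\mathbf Q_p$, Dotto, Emerton and Gee [DEG] construct the sheaf from Colmez's $D^\natural\boxtimes\mathbf P^1$.

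For $K\ne\mathbf Q_p$ we know of no construction in the literature. Under genericity hypotheses, lattices in tame types [EGS] and diagrams [DL] are known to be local. See [BHH+] for a recent discussion of the locality problem.

In §2.4 we define sheaves $\mathcal Q_m$ on $\mathcal X$, for $m\ge1$, with a smooth action of $G$ and central character $\psi$. The definition uses only $p$-adic Hodge theory and the classical local Langlands correspondence.

**Theorem 1.1.1.** *The sheaf $\mathcal Q_m$ is flat over $\mathcal O/p^m$, and $\mathcal Q_{m+1}/p^m=\mathcal Q_m$.*

1. *Each $\mathcal Q_m^{G_n}$ is coherent. Thus $L_\infty:=\varprojlim_{m,n}\mathcal Q_m^{G_n}$, formed with the trace maps, is a pro-coherent sheaf with an action of $G$.*
2. *For a finite smooth $\mathcal O/p^m[G_0]$-module $\sigma$ with central character $\psi^{-1}$, put $\mathfrak A(\sigma)=(\mathcal Q_m\otimes_{\mathcal O}\sigma)^{G_0}$. The functor $\mathfrak A$ is exact. Each $\mathfrak A(\sigma)$ is coherent, and is zero or Cohen–Macaulay of dimension $d$.*
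3. *Let $\sigma^\circ$ be a lattice in the dual of the locally algebraic type attached to a regular Hodge type and an inertial type compatible with $\psi$. Then $\varprojlim_m\mathfrak A(\sigma^\circ/p^m)$ is an $\mathcal O$-flat maximal Cohen–Macaulay sheaf on the corresponding potentially crystalline substack.*

Now let $(F,\bar\rho)$ satisfy Assumption 1.0.1. Let $Y_n$ be the Hilbert modular variety of minimal tame level and level $G_n$ at $p$, and let $\mathfrak m$ be the maximal ideal attached to $\bar\rho$ (see §4.1). Let $R_{\bar\rho}$ be the global deformation ring with determinant $\psi_F\chi_{\rm cyc}^{-1}$, minimal away from $p$ and unrestricted at $p$. Write $V_{\bar\rho}$ for the tensor induction of its universal representation, and $f:\operatorname{Spf}R_{\bar\rho}\to\mathcal X$ for restriction to $G_K$.

**Theorem 1.1.2.** *Suppose that Assumption 1.0.1 holds.*

1. *For every choice of patching data, the patched module $M_\infty$ of §4.2 is the pullback of $L_\infty$ to $\operatorname{Spf}R_\infty$.*
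2. *There are compatible isomorphisms of $R_{\bar\rho}[G_{\mathbf Q}\times G]$-modules*
$$\varinjlim_nH^d(Y_n,\mathcal O/p^m)_{\mathfrak m}\cong V_{\bar\rho}\otimes_{R_{\bar\rho}}f^*\mathcal Q_m .$$

**Corollary 1.1.3.** *Let $R$ be the fixed determinant lifting ring of $\bar\rho|_{G_K}$. As representations of $G$,*
$$\operatorname{Hom}_{G_{\mathbf Q}}\big(\bar V,\varinjlim_nH^d(Y_n,\mathbf F)[\mathfrak m]\big)\cong\operatorname{Ext}^{d+3}_{R/\varpi}\big(\mathbf F,\mathcal Q_1(R)/\varpi\big).$$

The geometric input is of independent interest. Let $C$ be a spherical completion of $\mathbf C_p$.

**Theorem 1.1.4.** *Let $\mathfrak X_0/\mathcal O_C$ be a smooth toroidal compactification of a Hilbert modular variety as in §3.1, and let $\mathfrak X_n$ be its normalization at level $G_n$. Over every affine open of $\mathfrak X_0$, the $p$-adic completion of the coordinate ring of $\varprojlim_n\mathfrak X_n$ is perfectoid.*

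For modular curves this is due to Lurie [Lur]. Scholze [Sch15] proves perfectoidness of the generic fibre, which gives such a statement only after blowing up. See also [Par] for recent work on proper Shimura varieties.

**Remark 1.1.5.** The conjecture of [EGH] also asserts that $L_\infty\otimes^{\mathbf L}_{\mathcal O[[G]]}-$ is fully faithful. We do not prove this. We also do not treat ramified $K$, or patched modules for quaternionic or unitary groups.

### 1.2. Overview of the Proof

**1.2.1. Main Construction.** By Theorem 1.1.4, the groups $H^d(\mathfrak X_n,W_r\mathscr O)$ approximate completed cohomology tensored with $W_r(\mathcal O_C)$. The dual of the $q$-expansion principle says that they are generated by classes supported at the cusps, which we call Poincaré series. These come from the Gelfand–Graev representation with Witt vector coefficients, so they can be written down locally. We define $\mathcal Q_m$ from the lattice spanned by their $\mathbf Z_p$-coordinates. Related uses of Kirillov models appear in [Col], [CW] and [How].

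**1.2.2. Proof of the Main Theorems.** The approximation is uniform in the tame level, so it survives patching. This gives a section, with $W_r(\mathcal O_C)$-coefficients, of the map from the local lattice to the patched module. The Witt vector Frobenius descends the section to $\mathbf Z_p$. Galois equivariance then removes the tensor induction.

**1.2.3. Removing the Global Assumption.** The closed points of $\mathcal X$ are semisimple. As in [Bao], which follows Kisin, they have dihedral globalizations. We take all of these over a single field $F$, and uniformity in the tame level then gives coherence.

**1.2.4. Organization of the Paper.** Section 2 is local and ends with the definition of $\mathcal Q_m$. Section 3 contains the geometry and Section 4 the patching argument. Section 5 deduces the main theorems.

### Notation and Conventions

The cyclotomic character has Hodge–Tate weight $1$. Artin maps send uniformizers to geometric Frobenius elements, and $\pi$ corresponds to $\mathrm{rec}(\pi\otimes|\det|^{-1/2})$. Put $\Gamma=G_{\mathbf Q_p}$. The field $C$ is algebraically closed, and every element of $\Gamma$ extends to an isometric automorphism of it. We fix compatible systems $\zeta_{p^n}$ and $p^\epsilon$ for $\epsilon\in\mathbf Q$.

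Let $Z$ and $\mathsf N\cong K$ be the centre and the upper unipotent subgroup of $G$. Put $a(y)=\operatorname{diag}(y,1)$ and $\bar G_n=G_n/(Z\cap G_n)$. Traces between levels are taken over quotients of the $\bar G_n$.

## 2. Preliminaries

### 2.1. Some Witt Vector Algebra

Write $W_r=W_r(\mathcal O_C)$. The ghost components $\mathrm{gh}_0,\dots,\mathrm{gh}_{r-1}$ identify $W_r$ with a bounded open lattice in $C^r$. Restriction and Frobenius $\mathsf R,\mathsf F:W_{r+1}\to W_r$ omit the last and the first ghost component respectively. We write $\mathsf V$ for the Verschiebung.

The surjection $\theta_r:A_{\inf}\to W_r$ has ghost components $\theta\varphi^j$ [BMS, §3]. It identifies $W_r/p$ with $\mathcal O_C^\flat/(p^\flat)^{a_r}$, where $a_r=1+p^{-1}+\dots+p^{1-r}$. Under this identification $\mathsf R$ is the projection and $\mathsf F$ is induced by $\varphi$. Since $p^r$ vanishes in $W_r(\mathbf F_p)$,
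$$p^r\in[p^{1/p^{r-1}}]\,W_r.\tag{2.1}$$
Almost mathematics refers to the ideal generated by the $[p^\epsilon]$ with $\epsilon>0$. We write $(-)_*$ for the module of almost elements.

Let $R$ be a complete Noetherian local $\mathcal O$-algebra with finite residue field. For an $R$-module $N$, put
$$N\hat\otimes W_r=N\otimes_R\varprojlim_j\big(R/\mathfrak m_R^j\otimes_{\mathbf Z_p}W_r\big).$$
Choose an orthonormal $\mathbf Z_p$-basis of $W_r$. An element $x\in N\hat\otimes W_r$ is then a family of coordinates that lie in a finitely generated submodule of $N$ and tend to zero. The functor $-\hat\otimes W_r$ is exact, and its values have no nonzero almost zero elements.

The *content* of $x$ is the submodule generated by its coordinates. It is the smallest $N'\subset N$ with $x\in N'\hat\otimes W_r$. It commutes with flat local base change, and it is the sum of the contents of the $[p^\epsilon]x$.

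If $N$ is finitely generated, then $N\hat\otimes W_r$ is linearly compact, because $C$ is spherically complete. Hence images and finite sums of closed submodules are closed.

**Lemma 2.1.1.** *Suppose that $p^mN=0$. Every sequence $x_r\in(N\hat\otimes W_r)_*$ with $\mathsf Fx_{r+1}=\mathsf Rx_{r+1}=x_r$ comes from a unique element of $N$.*

*Proof.* The group of such sequences is left exact in $N$, so we may assume $pN=0$. Put $t=(p^\flat)^\epsilon$. The element $tx_r$ is defined over a finitely generated submodule of $N$. Pass to a finite quotient of that submodule and choose an $\mathbf F_p$-basis. Every coefficient $y$ of $tx_r$ satisfies
$$y^p\equiv t^{p-1}y \pmod{(p^\flat)^{a_r}}.$$
For small $\epsilon$ this forces $y\in\mathbf F_pt$ modulo $(p^\flat)^{a_{r-1}}$. Hence $tx_{r-1}=tx$ for a unique $x\in N$. By uniqueness, $x$ is independent of $\epsilon$ and $r$. ∎

### 2.2. Galois Representations and Their Moduli

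A *chart* is a smooth morphism $\operatorname{Spf}A\to\mathcal X$ of constant relative dimension, with $A$ Noetherian and adic. A *versal ring* is a ring $R$ as in §2.1 with a formally smooth map $\operatorname{Spf}R\to\mathcal X$. Examples are the completions $\hat A_x$ of a chart at closed points, and power series rings over fixed determinant lifting rings. Let $B$ be a chart or a versal ring.

For $n\ge1$, finitely many Bernstein components of $G$ with central character $\psi$ have $G_n$-fixed vectors. Consider the potentially semistable substacks of weights $\{0,-1\}$ with the corresponding inertial types. Let $B_n$ be the maximal reduced $\mathcal O$-flat quotient of $B$ that maps to their union. We use three facts.

- For a chart, $A_n$ is topologically of finite type over $\mathcal O$. The formation of $B_n$ commutes with smooth base change and completion, and gives Kisin's rings for lifting rings. The nonzero rings $B_n/p$ are equidimensional, of dimension independent of $n$ [EG, §4.8].
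- The Bernstein centre $\mathfrak Z$ maps to $B_n[1/p]$, interpolating the local Langlands correspondence. This comes from the map to the stack of Weil–Deligne representations; see [EGH] and [Wan].
- The closed points of $\mathcal X_{\rm red}$ are the semisimple representations [EG, Theorem 6.6.3].

A versal ring $R$ carries a representation of $G_K$. Let $V$ be its tensor induction to $\Gamma$, which is free of rank $2^d$. Over $R_n[1/p]$ it has the Hodge–Tate weight $0$ with multiplicity one. Put
$$\mathcal L=\big((V\otimes_RR_n[1/p])\hat\otimes\mathcal O_{\mathbf C_p}\big)^\Gamma .$$
The next lemma shows that $\mathcal L$ is invertible. Its tautological inclusion is therefore a $\Gamma$-invariant element $h\in(V\otimes\mathcal L^{-1})\hat\otimes\mathcal O_C$. We place $h$ in every ghost component and put
$$J_r=\langle V^*\hat\otimes W_r,h\rangle\subset\mathcal L^{-1}\hat\otimes W_r .$$
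There is no Galois representation over a chart, but $J_r$ can still be approximated there.

**Lemma 2.2.1.** *The module $\mathcal L$ is invertible and commutes with base change. For a chart $A$, it comes from an invertible $A_n[1/p]$-module $\mathcal L$, functorial in $A$.*

*Given $r$ and $\epsilon>0$, there are finitely many $c_i\in\mathcal L^{-1}\otimes_{\mathbf Q_p}C^r$ over $A$ with the following property. For every $R=\hat A_x$, their $R\hat\otimes W_r$-span lies between $[p^\epsilon]J_r$ and $J_r$.*

*Proof.* Take the tensor product of the components of the universal $(\varphi,\Gamma)$-module at the $d$ embeddings of $K$. This is a projective étale $(\varphi,\Gamma)$-module for $\mathbf Q_p$ over $A_n$, and it corresponds to $V$ over every complete local ring. By Porat's theorem [Por], it descends functorially to an overconvergent module $D^\dagger$.

For large $l$, let $D_l$ be the base change of $D^\dagger$ along $\theta\varphi^{-l}$. It is projective over $A_n[1/p]\otimes\mathbf Q_p(\zeta_{p^l})$. Since $A_n$ is reduced, its Sen operator is semisimple with integral eigenvalues. So for large $l$, the module $\mathcal L=D_l^\Gamma$ is invertible, independent of $l$, and compatible with base change.

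Choose $e_i\in(D^\dagger)^*$ and $f_i\in D^\dagger$ with $\sum e_i\otimes f_i=\mathrm{id}$. Consider the closed subring
$$\mathbb S_s=\Big\{\sum_kp^k[x_k]:v(x_k)\ge-sk\Big\}\subset W(\mathbf C_p^\flat),\qquad v(p^\flat)=1.$$
We have $\varphi(e)=Xe$ for a matrix $X$ over $[p^\flat]^{-b}A_n\hat\otimes\mathbb S_s$, for some $b$ and $s$. Iterating gives
$$e=\varphi^{-1}(X)\cdots\varphi^{-k}(X)\,\varphi^{-k}(e).$$
Work over $R_n$, and let $k\to\infty$ modulo each power of the maximal ideal. We obtain $e_i\in[p^\flat]^{-b}V^*\hat\otimes\mathbb S_s$. The same holds for the $f_i$, and the constants do not depend on $x$.

By (2.1), for small $s'$ the map $\theta_r$ extends to $\mathbb S_{s'}$, with image in $[p^{-rs'}]W_r$. Also $\varphi^{-l}\mathbb S_s=\mathbb S_{s/p^l}$. So for $l$ large, independently of $x$,
$$\theta_r\varphi^{-l}(e_i)\in[p^{-\epsilon/2}]\,V^*\hat\otimes W_r,\qquad\theta_r\varphi^{-l}(f_i)\in[p^{-\epsilon/2}]\,V\hat\otimes W_r.\tag{2.2}$$

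For $r=1$, this identifies the scalar extension of $D_l$ to $\mathbf C_p$ with that of $V$. Tate's normalized traces then show that the two definitions of $\mathcal L$ agree. The same argument works over any $\mathcal O$-flat complete local ring mapping to the chart.

Finally put $c_i=[p^{\epsilon/2}]\langle\theta_r\varphi^{-l}(e_i),h\rangle$. The $j$-th ghost component of the pairing is computed in $D_{l-j}$, so $c_i$ is defined over $A$. The two inclusions follow from (2.2) and $\sum e_i\otimes f_i=\mathrm{id}$. ∎

### 2.3. Whittaker Models

Define $\mathbf e:K\to\mu_{p^\infty}$ by $\mathbf e(x/p^n)=\zeta_{p^n}^{\operatorname{tr}x}$ for $x\in\mathcal O_K$. Let
$$\mathcal G_r=\text{c-Ind}_{Z\mathsf N}^G(\psi\cdot[\mathbf e]),$$
formed with functions valued in $\mathcal O\otimes W_r$. The space $\mathcal G_r^{G_n}$ is spanned by the functions $\phi_{\mu,k,w}$ that are supported on $Z\mathsf Na(\mu)kG_n$ and take the value $w$ at $a(\mu)k$. Here $k\in G_0$, $w=\mathsf V^i[c]$ with $c\in\mathcal O_C$, and $0\ne p^i\mu\in p^{-n}\mathcal O_K$.

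Define $\mathrm{gh}_j:\mathcal G_r\to\mathcal G_1$, and a semilinear action of $\sigma\in\Gamma$, by
$$(\mathrm{gh}_j\phi)(g)=\mathrm{gh}_j\big(\phi(a(p^{-j})g)\big),\qquad(\sigma\phi)(g)=\sigma\big(\phi(a(\chi_{\rm cyc}(\sigma))^{-1}g)\big).$$
The set of tuples $(\mathrm{gh}_j\phi)_j$ is stable under $\sigma$. Omitting the first or last entry of such a tuple gives another. Galois descent from $\mathbf Q_p(\mu_{p^\infty})$ gives an $E$-form $\mathcal G$ of $\mathcal G_1[1/p]$.

We use the following facts from [BH03] and [Hel]. The $\mathfrak Z$-module $\mathcal G^{G_n}$ is finitely generated. On each Bernstein component, the twisted Jacquet module of $\mathcal G$ is free of rank one over the centre. Each fibre of $\mathcal G$ has a unique irreducible quotient, and this quotient is generic.

Applying the twisted Jacquet functor to the translates of a vector gives its *Whittaker coefficients*. For a Noetherian $B_n$-algebra $T$, let $\mathcal E_n(T)$ be the quotient of
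$$\mathcal G^{G_n}\otimes_{\mathfrak Z}\mathcal L^{-1}\otimes_{B_n}T$$
by the vectors whose Whittaker coefficients all vanish. Finitely many coefficients embed $\mathcal E_n(T)$ in a finite free $T[1/p]$-module, and $\mathcal E_n$ commutes with flat base change.

Write $\mathcal E_n(B)=\mathcal E_n(B_n)$. Since $B_n[1/p]$ is a direct factor of $B_{n+1}[1/p]$, the union $\mathcal E(B)=\bigcup_n\mathcal E_n(B)$ is a smooth representation of $G$.

**Lemma 2.3.1.** *The image of $\mathcal G_1^{G_n}$ in $\mathcal E_n(B)\otimes\mathcal L\otimes C$ is bounded.*

*Proof.* We have $\phi_{p\mu,1,1}=\Phi\,\phi_{\mu,1,1}$, where $\Phi=[G_na(p)^{-1}G_n]$. On each inertial type, $\Phi$ is killed by a power of $X$ times the characteristic polynomial of a Frobenius lift on the Weil–Deligne representation twisted by $\psi^{-1}$. By weak admissibility, the coefficients of this polynomial are power-bounded. So $\Phi$ is integral over $B_n$. The lemma follows, since only finitely many double cosets have $\mu$ of a given valuation. ∎

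### 2.4. The Sheaves

For a versal ring $R$, define
$$\mathrm{per}_r:\mathcal G_r\to(V\otimes\mathcal E(R))\hat\otimes W_r,\qquad\phi\mapsto(h\otimes\mathrm{gh}_j\phi)_{0\le j<r}.$$

**Definition 2.4.1.** Let $\Pi_{n,r}(R)$ be the smallest $R$-submodule of $\mathcal E_n(R)$ such that
$$\mathrm{per}_r(\mathcal G_r^{G_n})\subset(V\otimes\Pi_{n,r}(R))\hat\otimes W_r .$$
Put $\Pi(R)=\bigcup_{n,r}\Pi_{n,r}(R)$. Let $\mathcal Q_m(R)$ be the quotient of $\Pi(R)/p^m$ by the elements whose support has dimension less than that of the nonzero rings $R_n/p$.

Each $\Pi_{n,r}(R)$ is finitely generated by Lemma 2.3.1, and $\Pi(R)$ is $G$-stable.

**Proposition 2.4.2.** *For every chart $A$, there is a unique finitely generated submodule $\Pi_{n,r}(A)\subset\mathcal E_n(A)$ that induces $\Pi_{n,r}(\hat A_x)$ at every closed point $x$. Consequently, the modules $\mathcal Q_m(R)$ are the pullbacks of a $G$-equivariant sheaf $\mathcal Q_m$ on $\mathcal X$, which is a union of coherent sheaves.*

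*Proof.* For each $\epsilon$, take $c_i$ as in Lemma 2.2.1. Let $\Pi^\epsilon$ be the $A$-span of the coordinates of the elements
$$c_i\cdot(\mathrm{gh}_j\phi)_j\in\mathcal E_n(A)\otimes C^r,\qquad\phi\in\mathcal G_r^{G_n}.$$
It is finitely generated by Lemma 2.3.1. By Lemma 2.2.1 and the properties of contents, $\sum_\epsilon\Pi^\epsilon$ induces $\Pi_{n,r}(\hat A_x)$ at every $x$. By (2.1), this sum lies in $p^{-r}\Pi^\epsilon$ for small $\epsilon$, as one checks at each $x$. Hence it is finitely generated.

Uniqueness follows from faithful flatness of completion, and it implies compatibility with smooth maps of charts. Discarding sections with support of smaller dimension commutes with smooth base change and with completion. The last assertion follows by descent. ∎

## 3. Hilbert Modular Varieties

### 3.1. Integral Models

Fix a totally real field $F$ with $F\otimes\mathbf Q_p=K$. Call a tame level $U^p$ *admissible* if it is sufficiently small and if $\det U^p$ and $U^p\cap\mathbf A_F^\times$ have the same Sylow pro-$p$ subgroup.

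The centre acts on the Shimura variety of level $U^pG_n$ through a finite class group. Since $p$ is odd, the Sylow $p$-subgroup of this class group freely permutes the geometric components. Let $Y_n$ be the quotient. For $n'\ge n\ge1$, the map $Y_{n'}\to Y_n$ is a torsor under $\bar G_n/\bar G_{n'}$.

Let $\mathfrak X_0/\mathcal O_C$ be a smooth projective toroidal compactification of the integral model of $Y_0$ ([Rap]; see also [Dia, §7]). Let $\mathfrak X_n$ be its normalization in $Y_{n,C}$, with generic fibre $X_n$. We use the standard local descriptions of this tower.

**(I)** Étale locally on the interior of $\mathfrak X_0$, the tower is a disjoint union of copies of a tower $\mathfrak M_n$ or $\mathfrak M_n/\{\pm1\}$. Here $\mathfrak M_0$ is one of finitely many Hilbert–Blumenthal moduli schemes, chosen independently of $U^p$. The scheme $\mathfrak M_n$ is its normalization in the space of level $p^n$ structures with fixed Weil pairing.

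**(B)** The completion of $\mathfrak X_0$ at a boundary point is a completion of a toric scheme with monomials $q^\nu$, $\nu\in\Lambda\cap\sigma^\vee$. Here $\Lambda\subset F$ is a fractional ideal prime to $p$. Its preimage in $\mathfrak X_n$ is a disjoint union of copies of the cover obtained by replacing $\Lambda$ with $p^{-n}\Lambda$. At infinite level, the stabilizer of a copy in $\bar G_n$ is the Kummer group $p^n\operatorname{Hom}(\Lambda,\mathbf Z_p(1))$.

In (B), we complete over $W(\bar{\mathbf F}_p)$ and then extend scalars to $\mathcal O_C$. These completions are flat.

### 3.2. Perfectoidness

Let $\operatorname{Spec}\bar B$ be a small affine open of the special fibre of $\mathfrak M_0$, and let $H$ be the universal $p$-divisible group over it. Trivialize each summand of the Hodge bundle $\omega=\bigoplus_\tau\omega_\tau$. For sections $\alpha_1,\alpha_2$ of $T_pH$, write $s_{i\tau}$ for the components of their Hodge–Tate images in $\omega$.

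Over a valuation ring, the next lemma is a case of Fargues's bound on the cokernel of the Hodge–Tate map. We need it over arbitrary rings.

**Lemma 3.2.1.** *Let $T'$ be a $\bar B\otimes\mathcal O_C/p$-algebra. Suppose that $\alpha_1,\alpha_2\in T_pH(T')$ satisfy $e_p(\alpha_1,\lambda\alpha_2)=\zeta_p^{\operatorname{tr}\lambda}$ for all $\lambda\in\mathcal O_K$. Then $\zeta_p-1\in(s_{1\tau},s_{2\tau})$ for every $\tau$.*

*Proof.* By faithful flatness, we may replace $\bar B$ by its perfection. Let $T$ be the coordinate ring of $(T_pH)^2$, which maps to $T'$. Then $T=\tilde T/I$, where $\tilde T$ is the completion of $(\varprojlim_pH)^2$ along $(T_pH)^2$. The ring $\tilde T$ is perfect. The ideal $I$ is generated by a regular sequence, namely the $2d$ coordinates of the formal group of $H^2$. Frobenius identifies $T$ with $\tilde T/I^{[p]}$. Let $D$ be the divided power envelope of $I$, completed for its filtration.

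Each $\alpha_i$ is a map $\mathbf Q_p/\mathbf Z_p\to H$ over $T$. Evaluate the induced map of covariant Dieudonné crystals on $D$. In a symplectic basis adapted to the Hodge filtration, we get vectors with $\tau$-components $(u_{i\tau},v_{i\tau})$. Up to sign, the $v_{i\tau}$ are the logarithms of the tautological points of the formal group [SW, §§3.2, 3.5]. So they form a basis of $I/I^2$. Put $\Delta_\tau=u_{1\tau}v_{2\tau}-u_{2\tau}v_{1\tau}$.

Let $\tilde\zeta(\lambda)\in1+I$ be the canonical lift attached to the Weil pairing of $\alpha_1$ and $\lambda\alpha_2$. Modulo $I^{[p]}$ it equals $\varphi(e_p(\alpha_1,\lambda\alpha_2))$. Apply functoriality to the composite $\mathbf Q_p/\mathbf Z_p\to H\to\mu_{p^\infty}$. After fixing a sign, we obtain
$$\tilde\zeta(\lambda)=\prod_\tau\exp\big(\tau(\lambda)\Delta_\tau\big).\tag{3.1}$$

The relative Frobenius of $H$ induces a surjection from the crystal onto $\varphi^*\omega$. It sends the vector attached to $\alpha_i$ to the Frobenius pullback of its Hodge–Tate image. So in a suitable basis, one $\tau$-coordinate of that vector is $\varphi(s_{i\tau'})$, where $\tau=\varphi\circ\tau'$. Hence
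$$\Delta_\tau\in\big(\varphi(s_{1\tau'}),\varphi(s_{2\tau'})\big)D.\tag{3.2}$$

Comparing graded rings shows that $D=\prod_{\mathbf k}(\tilde T/I^{[p]})\,\gamma_{p\mathbf k}(v)$. The factors with $\mathbf k\ne0$ form an ideal. We obtain a ring homomorphism $\rho:D\to T\to T'$ that kills $\gamma_k(v_{i\tau})$ for $k\ge p$, and such that $\rho\circ\varphi$ is the given map $T\to T'$.

Fix $\tau$, and put $x=\rho(u_{1\tau}v_{2\tau})$, $y=\rho(u_{2\tau}v_{1\tau})$ and $\delta_\tau=x-y$. Then $x^p=y^p=0$, and
$$\rho(\gamma_k\Delta_\tau)=\sum_{i+j=k,\ \ i,j<p}\frac{x^i(-y)^j}{i!\,j!}.$$
For $k<p$ this is $\delta_\tau^k/k!$. For $k\ge p$ it vanishes on substituting $y=x$, because $x^k=0$. So for every $k\ge2$ it lies in $\mathfrak n\delta_\tau$, where $\mathfrak n$ is the nilradical of $T'$.

Let $\mathfrak d$ be the ideal generated by $\zeta_p-1$ and all the $\delta_\tau$. Applying $\rho$ to (3.1) gives
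$$(\zeta_p-1)\sum_\tau\tau(\lambda)\equiv\sum_\tau\tau(\lambda)\delta_\tau\pmod{\mathfrak n\mathfrak d}.$$
By independence of characters, $\delta_\tau\equiv\zeta_p-1$ modulo $\mathfrak n\mathfrak d$. Nakayama's lemma shows that each $\delta_\tau$ generates $\mathfrak d$. Now apply $\rho$ to (3.2). ∎

Put $c=1/(p-1)$, so that $c<1/2$.

**Lemma 3.2.2.** *Let $B_0\subset B_1\subset\cdots$ be the rings of power-bounded elements in a tower of reduced $C$-affinoids with finite transition maps. Put $B_\infty=\bigcup B_n$. Let $B_0\subset S\subset B_\infty$ be a subring with $S[1/p]=B_\infty[1/p]$. Suppose that*

- *(a) $S/p$ is generated over its $p$-th powers by finitely many elements $t_1,\dots,t_k\in S$;*
- *(b) $p^c\,\Omega^1_{S/p}=0$.*

*Then the $p$-adic completion of $B_\infty$ is perfectoid.*

*Proof.* We construct a ring $S\subset S'\subset B_\infty$ that satisfies (a) and (b), and in which every element of $S$ is a $p$-th power modulo $p^{1/2}$.

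By (b) and the conormal sequence, there are polynomials $f_i=\sum_Ju_{iJ}^pX^J$, for $1\le i\le k$ and with $u_{iJ}\in S$, such that
$$f(t)\equiv0,\qquad\partial f(t)\equiv p^c\cdot\mathrm{Id}\pmod{pS}.$$
Put $g_i=\sum_Ju_{iJ}X^J$, and choose $n$ such that $B_n$ contains $t$ and $u$.

Adjoin roots $y_0=t^{1/p}$ to $B_n[1/p]$, and work in the power-bounded elements of the resulting reduced affinoid algebra. Modulo $p^{1/p}$ we have $g(y_0)\equiv0$ and $\partial g(y_0)\equiv p^{c/p}\mathrm{Id}$. Since $2c<1$, Hensel's lemma gives a unique $y$ with
$$g(y)=0,\qquad y\equiv y_0\pmod{p^{(1-c)/p}}.$$
The group $\mu_p^k$ fixes $y_0$ modulo $p^c$, so by uniqueness it fixes $y$. Thus $y\in B_n^k$. The entries of
$$z=p^{-1/2}(y^p-t),\qquad w=p^{-1/(2p)}\big(\partial g(y)-p^{c/p}\mathrm{Id}\big)$$
also lie in $B_n$. Put $S'=S[y,z,w]$. It satisfies (a) and has the required property on $p$-th powers.

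We check (b) for $\Omega=\Omega^1_{S'/p}$. The differentials of elements of $S$ lie in $p^{1/2}\Omega$. Expanding the congruence $f(t+p^{1/2}z)\equiv g(y)^p=0$ modulo $pS'$ gives $z\in p^{1/2-c}S'$. Differentiating $g(y)=0$ gives $p^{c/p}dy\in p^{1/2}\Omega$. Differentiating the definition of $w$ then gives $p^{(c+1/2)/p}dw\in p^{1/2}\Omega$. Therefore
$$p^{1/p}\Omega\subset p^{1/2-c}\cdot p^{1/p}\Omega .$$
So $p^{1/p}\Omega=0$, which implies (b).

Iterate this construction and take the union. Its completion is a quotient of a perfectoid ring. Such a ring surjects onto its perfectoidization [BS, Theorem 7.4]. Hence the completion of $B_\infty[1/p]$ for the supremum norm is perfectoid. Its unit ball is the completion of $B_\infty$. ∎

*Proof of Theorem 1.1.4.* First consider the tower $\mathfrak M_n$ over a small affine open $\operatorname{Spf}B_0$. Let $S\subset B_\infty$ be generated by $B_0$ and the coordinates of the universal basis $\alpha_1,\alpha_2$ of $T_pH$. Then $S[1/p]=B_\infty[1/p]$.

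Multiplication by $p$ on $H$ factors through Frobenius modulo $p$. So $S/p$ is generated by $B_0$ and $p$-th powers, which gives (a). It also shows that $\Omega^1_{S/p}$ is generated by $\Omega^1_{B_0}\cong\bigoplus_\tau\omega_\tau^{2}$.

The Hodge–Tate image of $\alpha_i$ is a horizontal section of the Dieudonné crystal that lies in $\omega$. Its image under the Kodaira–Spencer map therefore vanishes in $\Omega^1_{S/p}$. This says that $s_{i\tau}$ kills the image of $\omega_\tau^2$. Lemma 3.2.1 now gives (b), and Lemma 3.2.2 applies.

For $\mathfrak X_n$, normality reduces the theorem to surjectivity of Frobenius modulo $p$ at infinite level. This can be checked étale locally, or after completion at closed points of $\mathfrak X_0$. It holds on the interior by (I), since taking $\{\pm1\}$-invariants is exact. It holds at the boundary by (B). ∎

### 3.3. A Uniform Comparison Theorem

Hecke correspondences away from $p$ act on $H^d(\mathfrak X_n,W_r\mathscr O)$. Indeed, by (B), refining the fan does not change this group. Moreover, a finite cover of normal schemes has a trace map on Witt vectors, given by summing conjugates.

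**Proposition 3.3.1.** *There are compatible Hecke-equivariant almost homomorphisms*
$$\iota:H^d(\mathfrak X_n,W_r\mathscr O)/p^m\to H^d(Y_n,\mathbf Z/p^m)\otimes W_r .$$
*In the limit over $m$, they induce the Hodge–Tate map $H^d(X_n,\mathscr O)\to H^d(Y_n,\mathbf Q_p)\otimes C$ on each ghost component.*

*Given $n,r,m$ and $\epsilon>0$, there is an $n'\ge n$, independent of the admissible level $U^p$, with the following property. The transition maps from level $n$ to level $n'$ on $\ker\iota$ and on $\operatorname{coker}\iota$ are killed by $[p^\epsilon]$.*

*Proof.* Let $\mathscr O_n$ be the direct image of the structure sheaf of $\mathfrak X_n$ on $\mathfrak X_0$, and put $\mathscr O_\infty=\varinjlim\mathscr O_n$. By (B), the towers $X_n$ and $Y_n$ have the same $\mathbf Z/p^m$-cohomology in the limit.

Scholze's primitive comparison theorem [Sch13, Theorem 5.1] gives an almost isomorphism $H^i(X_n,\mathbf F_p)\otimes\mathcal O_C/p\cong H^i(X_n,\mathscr O^+/p)$. By Theorem 1.1.4 and almost acyclicity of affinoid perfectoids, the limit of the right side is almost $H^i(\mathfrak X_0,\mathscr O_\infty/p)$. Dévissage in $r$ and $m$ gives
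$$R\Gamma(\mathfrak X_0,W_r\mathscr O_\infty/p^m)\cong^a\varinjlim_nR\Gamma(Y_n,\mathbf Z/p^m)\otimes W_r .$$
Apply $R\Gamma(\bar G_n,-)$. We define $\iota$ to be the map induced by
$$W_r\mathscr O_n/p^m\longrightarrow R\Gamma(\bar G_n,W_r\mathscr O_\infty/p^m).\tag{3.3}$$
The asserted compatibilities follow from naturality.

Call a family of direct systems, indexed by $U^p$, *negligible* if it has the uniform vanishing property in the statement. Negligibility is preserved by subquotients and extensions. By the hypercohomology spectral sequence, it suffices to show that the cohomology sheaves of the cone of (3.3) are negligible. By dévissage we may take $r=m=1$. These sheaves are then quasi-coherent and commute with flat base change. Their colimit over $n$ is zero.

On the interior, (I) reduces us to finitely many fixed affine opens of the schemes $\mathfrak M_0$. There the target of (3.3) is almost the complex of nearby cycles of $\mathscr O^+/p$. Its cohomology is almost finitely generated, by Zavyalov's theorem [Zav, §1.4]. A direct system of almost finitely generated modules with zero colimit has the required property.

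At a boundary point, use (B) and Shapiro's lemma. We must compute the cohomology of the Kummer group on the lines $(\mathcal O_C/p)q^\nu$. Fix $l>n$.

- If $\nu\notin p^{-l}\Lambda$, the cohomology at level $n$ is killed by $\zeta_{p^{l-n}}-1$.
- If $\nu\in p^{-l}\Lambda$, then $q^\nu\in\mathscr O_l$. Restriction from level $l$ to level $l+1$ kills all cohomology in positive degree.

So the transition map from $n$ to $l+1$ on the cohomology of the cone is killed by $\zeta_{p^{l-n}}-1$. This bound does not depend on the boundary point or on $U^p$. ∎

### 3.4. Poincaré Series

The space $H^0(X_n,\Omega^d)$ consists of the cusp forms of parallel weight two. At the cusp $g\in\mathrm{GL}_2(\mathbf A_F^\infty)$, a form $f$ has an expansion
$$f=\sum_{\nu\gg0}\mathrm{Nm}(\nu)\,W_f(a(\nu)g)\,q^\nu\,d\log q .$$
Here $W_f$ is the finite Whittaker function, and $d\log q$ is the top form attached to a fixed basis of $\mathcal O_F$. We choose complex embeddings so that $W_f$ transforms by $\mathbf e^{-1}$ under $\mathsf N$. We use the canonical model for which
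$$W_{\sigma f}\big(a(\hat\chi_{\rm cyc}(\sigma))g\big)=\sigma W_f(g),\qquad\sigma\in G_{\mathbf Q},\tag{3.4}$$
where $\hat\chi_{\rm cyc}$ takes values in $\hat{\mathbf Z}^\times$. We divide the Serre duality pairing at level $n$ by $p^{3nd}$, which makes it independent of $n\ge1$.

Choose cusps $a(y)$, with $y$ an idele away from $p$, that meet every component of $\mathfrak X_0$. Choose a zero-dimensional stratum over each. Let $\Sigma\subset\mathfrak X_n$ be the preimage of these strata. It lies over the cusps $g=a(y)k$ with $k\in G_0$.

By (B), $\mathfrak X_n$ is smooth along $\Sigma$. So $H^d_\Sigma(\mathfrak X_n,W_r\mathscr O)$ is generated by the Čech classes $\mathsf V^i[cq^{-\nu}]$, with $\nu\in p^{-n}\Lambda$ in the interior of $\sigma^\vee$. Every totally positive $\nu\in p^{-n}\Lambda$ occurs. We call the images of these classes in $H^d(\mathfrak X_n,W_r\mathscr O)$ *Poincaré series*.

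**Proposition 3.4.1.** *The Poincaré series generate $H^d(\mathfrak X_n,W_r\mathscr O)$. Put $w=\mathsf V^i[c]$ and $\mu=\nu/p^i$. If $\nu\gg0$, the $j$-th ghost component of $\mathsf V^i[cq^{-\nu}]$ pairs with $f$ to give*
$$\mathrm{gh}_j(w)\,p^{-2nd}\,|p^j\mu|_K^{-1}\,W_f(a(p^j\mu)g),\tag{3.5}$$
*up to an element of $\mathbf Z_p^\times$ independent of $j$ and $f$. Otherwise the pairing is zero.*

*Proof.* Every irreducible component of the special fibre of $\mathfrak X_n$ surjects onto a component of the special fibre of $\mathfrak X_0$. It therefore meets $\Sigma$. By Lichtenbaum's theorem, the complement of $\Sigma$ in the special fibre has no coherent cohomology in degree $d$. So $H^d_\Sigma\to H^d$ is surjective on the special fibre. Nakayama's lemma gives the case $r=1$, and the $\mathsf V$-filtration gives the general case.

The $j$-th ghost component is $\mathrm{gh}_j(w)q^{-p^j\mu}$, and the pairing is a residue. Up to a unit, $d\log q$ is $p^{nd}$ times the logarithmic form in the coordinates at level $n$. This gives (3.5). ∎

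## 4. Patching

Throughout this section we impose Assumption 1.0.1.

### 4.1. Setup

By (4) and Chebotarev's theorem, we can choose a place $v_0$ of large norm above a prime $\ell$ as in (4). All lifts of $\bar\rho$ are unramified at $v_0$.

Let $Q$ be a possibly empty set of Taylor–Wiles places. It is equipped with a Frobenius eigenvalue at each place, and with a quotient $\Delta_Q=(\mathbf Z/p^k)^{\#Q}$ of $\prod_{v\in Q}k(v)^\times$. We use the following tame level.

- At $v_0$, take the pro-$v_0$ Iwahori subgroup.
- At $v\in Q$, take the subgroup of the Iwahori on which the ratio of the diagonal entries is trivial in $\Delta_Q$.
- At every other $v$, take $U_1$ of the conductor of $\bar\rho$, enlarged by the $p$-part of the central units.

This level is admissible.

Let $\mathfrak m$ be the maximal ideal determined by $\bar\rho$, the eigenvalues at $Q$, and a chosen eigenvalue at $v_0$. At places dividing the level, we use the transposes of the usual operators $U_v$. Let $\mathbf T=\mathbf T_n(Q)$ be the algebra generated by all Hecke and diamond operators away from $p$, acting on
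$$H_n(Q)=H^d(Y_n,\mathcal O)_{\mathfrak m}.$$
Let $R_Q$ be defined like $R_{\bar\rho}$, but with no condition at $Q$. We recall three standard inputs.

**Vanishing.** By (1), (4) and [CT, Theorem B], $H^i(Y_n,\mathbf F)_{\mathfrak m}=0$ for $i\ne d$. Hence $H_n(Q)$ is projective among $\mathcal O[\Delta_Q\times G_0/G_n]$-modules with central character $\psi$. Its invariants and coinvariants compute the cohomology at lower levels.

**Minimal level.** By (3), every contributing automorphic representation is minimally ramified away from $p$ and $Q$, and its localized tame invariants form a line. By local–global compatibility, each $U_v$ is zero or is a Frobenius eigenvalue on a rank one subquotient of the Galois representation over $\mathbf T$. So $\mathbf T$ is a reduced quotient of $R_Q$. This is Wiles's lemma, used in the same way in [Bao].

Let $y_0$ generate the inverse different. The usual formulas for Fourier coefficients give elements $t_y\in\mathbf T$ such that, on the forms dual to $H_n(Q)$,
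$$W_f(a(y)g)=W_{t_yf}(a(y_0)g)\quad(g\in G),\qquad t_{y_0}=1,\qquad t_{py}=\langle p\rangle t_y.\tag{4.1}$$
Here $y$ is an idele away from $p$, and $\langle p\rangle\in\Delta_Q$ is the action of $a(p)$ at the tame places.

**Galois action.** The Galois representation on each eigenspace is the tensor induction [BL]. By (2) and Carayol's lemma,
$$H_n(Q)=V\otimes_{\mathbf T}M_n(Q),\qquad M_n(Q):=\operatorname{Hom}_{\mathbf T[G_{\mathbf Q}]}(V,H_n(Q)).$$
Since $p$ is inert, $V|_\Gamma$ is the representation of §2.2.

**Proposition 4.1.1.** *There are $\mathbf T$-linear isomorphisms $\kappa_Q:\mathcal E_n(\mathbf T)\to M_n(Q)[1/p]$, compatible in $n$ and $G$-equivariant in the limit, with the following property. The $\mathbf T\otimes W_r$-span of $\kappa_Q\,\mathrm{per}_r(\mathcal G_r^{G_n})$ is the image of*
$$\iota:\mathcal O\otimes H^d(\mathfrak X_n,W_r\mathscr O)\to H_n(Q)\otimes W_r .$$

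*Proof.* The map $\iota$ is an honest map here, because $(W_r)_*=W_r$. The Hodge–Tate decomposition identifies the $\mathbf Q_p$-rational part of $H^d(X_n,\mathscr O)_{\mathfrak m}$ with $\mathcal L\otimes M_n(Q)[1/p]$.

By Serre duality, the formula
$$\langle\beta(\phi),f\rangle=\int_{Z\mathsf N\backslash G}\phi(g)\,W_f(a(y_0)g)\,dg$$
defines a $G$-equivariant map $\beta$ from $\mathcal G_1[1/p]$ to $\varinjlim_nH^d(X_n,\mathscr O)_{\mathfrak m}$. By (4.1), its projection to each automorphic constituent is nonzero.

By Lang's theorem, there is a unit $u\in(\mathcal O[\Delta_Q]\otimes W(\bar{\mathbf F}_p))^\times$ with $\varphi(u)=\langle p\rangle u$. The prime-to-$p$ part of $\hat\chi_{\rm cyc}$ takes the value $p$ on an arithmetic Frobenius. So (3.4) shows that $u^{-1}\beta$ is $\Gamma$-equivariant. Descending to $E$ and tensoring with $\mathcal L^{-1}$ gives $\kappa_Q$. It is an isomorphism, because on each constituent both sides come from the same irreducible generic representation.

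Normalize $dg$ so that $Z\mathsf Na(\mu)kG_n$ has volume $p^{-2nd}|\mu|_K^{-1}$. By (3.5) and (4.1), a Poincaré series has, up to a unit of $\mathbf Z_p$, the ghost components
$$t_{\mu y}\,\langle p\rangle^j\,\beta(\mathrm{gh}_j\phi_{\mu,k,w})=t_{\mu y}\,\varphi^j(u)\,\kappa_Q(h\otimes\mathrm{gh}_j\phi_{\mu,k,w}).$$
The tuple $(\varphi^j(u))_j$ is the image of $u$ in $(\mathbf T\otimes W_r)^\times$. Proposition 3.4.1 therefore shows that the image of $\iota$ lies in the stated span.

Conversely, every $\mu\in K^\times$ can be approximated by a totally positive element of $F$. We may then choose the cusp so that $\mu y=y_0$ away from $p$. Since the image of $\iota$ is a $\mathbf T\otimes W_r$-module, it contains the span. ∎

### 4.2. Ultrapatching

We patch with an ultrafilter as in [Sch18, §9], using one framing at $p$. Let $R$ be the fixed determinant lifting ring of $\bar\rho|_{G_K}$. Choose Taylor–Wiles data $Q_j$, all of the same size $s\ge d$, with $\Delta_{Q_j}=(\mathbf Z/p^j)^s$. Put
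$$R_\infty=R[[x_1,\dots,x_{s-d}]],\qquad S_\infty=\mathcal O[[y_1,\dots,y_s,z_1,z_2,z_3]].$$
We may arrange that $R_\infty$ surjects onto each framed ring $R_{Q_j}[[z]]$. Write $R_{\infty,n}=(R_\infty)_n$. When nonzero, it is equidimensional of dimension $\dim S_\infty$ [Kis08].

Patching the modules $M_n(Q_j)[[z]]$ gives a map $S_\infty\to R_\infty$ and $R_{\infty,n}$-modules $M_n$. Put
$$M=\varinjlim_nM_n,\qquad M_\infty=\varprojlim_{n,\ \mathrm{trace}}M_n .$$
By Poincaré duality, $M_\infty$ is the patched completed homology with the factor $V$ removed. The usual properties hold.

- The group $G$ acts smoothly on $M$, and $M^{G_n}=M_n$.
- Each $M_n$ is finite projective among $S_\infty[G_0/G_n]$-modules with central character $\psi$.
- We have $M_n/(y,z)=M_n(\varnothing)$, compatibly with a surjection $R_\infty/(y,z)\to R_{\bar\rho}$.

Put $\mathfrak b_k=((1+y_i)^{p^k}-1,\,z_i^k)$ and $\mathfrak a_k=\mathfrak b_k+(p^k)$. For $j\ge k$,
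$$M_n(Q_j)[[z]]/\mathfrak b_k=M_n(Q)\otimes\mathcal O[z]/(z_i^k),\tag{4.2}$$
where $Q$ is $Q_j$ with the quotient $(\mathbf Z/p^k)^s$.

By Proposition 4.1.1 and Definition 2.4.1, specialization followed by $\kappa_{Q_j}$ maps $\Pi_{n,r}(R_\infty)$ into $M_n(Q_j)[[z]]$. These maps patch to an $R_\infty[G]$-linear map
$$\kappa:\Pi:=\Pi(R_\infty)\longrightarrow M .$$
Given $k$ and finitely many pairs $(n,r)$, we can choose $j$ such that the modules (4.2) and the maps between them agree with the patched ones modulo $\mathfrak a_k$. We call this a *$k$-approximation*.

**Lemma 4.2.1.** *The module $M_n$ is faithful over $R_{\infty,n}$.*

*Proof.* The ring is reduced, and the module is maximal Cohen–Macaulay. Automorphic points are smooth points of the generic fibre. So it suffices to find, on each component of $R_n$, a modular lift of $\bar\rho$ that is minimal away from $p$.

For potentially Barsotti–Tate components, this is the theorem on lifts with prescribed local components of [Gee, §3.1]; see also [GK, §4.4]. It rests on Kisin's modularity theorem. There is at most one further component, consisting of twists of semistable representations. It contains a modular point by [BD, Théorème 3.2.2]. ∎

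In particular, $R_{\infty,n}$ is finite over $S_\infty$.

### 4.3. Patching the Poincaré Series

Let $\mathcal P_{n,r}\subset(V\otimes\Pi_{n,r}(R_\infty))\hat\otimes W_r$ be the closed $R_\infty\hat\otimes W_r$-span of $\mathrm{per}_r(\mathcal G_r^{G_n})$. Put $\mathcal P_r=\bigcup_n\mathcal P_{n,r}$ and $\mathcal H_{n,r}=(V\otimes M_n)\hat\otimes W_r$.

**Proposition 4.3.1.** *Given $n,r,m$ and $\epsilon>0$, there is an $n'$, depending only on these and on $F$, such that:*

1. *$[p^\epsilon]\mathcal H_{n,r}\subset\kappa(\mathcal P_{n',r})+p^m\mathcal H_{n',r}$;*
2. *if $\xi\in\mathcal P_{n,r}$ and $\kappa(\xi)\in p^m\mathcal H_{n,r}$, then $[p^\epsilon]\xi\in p^m\mathcal P_{n',r}$.*

*Thus $\kappa:\mathcal P_r/p^m\to(V\otimes M/p^m)\hat\otimes W_r$ is an almost isomorphism.*

*Proof.* Take $n'$ from Proposition 3.3.1, applied with $\epsilon/2$. By Proposition 4.1.1, the analogues of (1) and (2) hold for every $Q$. For (2), first apply a Hecke operator that acts as the idempotent of $\mathfrak m$ on étale cohomology. The resulting coherent class lies in the kernel of $\iota$ modulo $p^m$. By flatness, both statements also hold for the modules (4.2).

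Using $k$-approximations, we see that (1) holds modulo every $\mathfrak a_k$. Its right side is closed by linear compactness. This proves (1).

For (2), take a $k$-approximation with $k\ge m$. Let $I_k$ be the kernel of
$$R_{\infty,n'}\to\mathbf T_{n'}(Q)\otimes\mathcal O[z]/(z_i^k).$$
This ideal kills $M_{n'}/\mathfrak a_k$. By Lemma 4.2.1 and Chevalley's lemma, $I_k$ tends to zero in the adic topology.

The statement at finite level gives $\xi_k\in\mathcal P_{n',r}$ such that $\kappa_Q$ kills the specialization of $[p^\epsilon]\xi-p^m\xi_k$. Since $\kappa_Q$ is injective, the Whittaker coefficients of this element vanish modulo $I_k$. Fix finitely many coefficients that embed $\mathcal E_{n'}(R_\infty)$ in a free module. Their denominators are bounded on $\mathcal P_{n',r}$. Hence $p^m\xi_k$ converges to $[p^\epsilon]\xi$. Since $p^m\mathcal P_{n',r}$ is closed, (2) follows. ∎

It remains to remove $W_r$ and $V$. Since $2^d$ is invertible, we can write $\operatorname{End}(V)=R_\infty\oplus\mathrm{ad}^0V$. Call $\xi\in M$ *good* if $(\mathrm{ad}^0V)_\Gamma\otimes R_\infty\xi$ is a torsion $S_\infty$-module. The congruence in the next proof is adapted from [Sch18, §7].

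**Lemma 4.3.2.** *Every element of $M$ is congruent modulo $p^m$ to a good element.*

*Proof.* Let $\xi\in M_n$ with $n\ge m$. Choose $b\in\mathcal O_K$ whose reduction generates a normal basis of the residue field. Consider the surjective homomorphism
$$\lambda:\bar G_n\to\mathbf Z/p^m,\qquad1+p^nX\mapsto\operatorname{tr}_{K/\mathbf Q_p}\big(b(X_{11}-X_{22})\big).$$
By projectivity, $\xi$ is the trace of some $\xi'\in M^{\ker\lambda}$. Then $\xi-p^m\xi'$ has trace zero. We show that it is good.

Rationally, this vector is a sum of eigenvectors for nontrivial characters that factor through $\lambda$. An irreducible representation containing such a character contains a split fundamental stratum. By [BH06, §14.2], it is a principal series attached to characters $\chi_1,\chi_2$ with
$$(\chi_1/\chi_2)(1+p^lx)=\zeta^{\operatorname{tr}(bx)},\qquad x\in\mathcal O_K,$$
for some $l\ge1$ and some primitive $p$-th root of unity $\zeta$. Local–global compatibility passes to the patched limit. So $\xi-p^m\xi'$ is supported on components with such inertial types.

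On such a component, inertia acts on $D_{\rm pst}(V|_{G_K})$ through the $2^d$ characters
$$\prod_{\sigma\in\operatorname{Gal}(K/\mathbf Q_p)}\chi_{i(\sigma)}^\sigma,\qquad i(\sigma)\in\{1,2\}.$$
They are distinct, by the choice of $b$. Hence every endomorphism of $V$ is diagonal in their eigenbasis.

The Hodge filtration deforms freely [Kis08, §3.3]. So at a general point of the component, none of the $d$ Hodge lines is an inertial eigenline. Their tensor product is the last step of the filtration on $D_{\rm dR}(V)$, and all its coordinates in the eigenbasis are nonzero. A diagonal endomorphism that preserves it is scalar. Thus $(\mathrm{ad}^0V)_\Gamma$ vanishes at the generic point of each such component, which proves the claim. ∎

**Theorem 4.3.3.** *The map $\kappa$ induces isomorphisms $\mathcal Q_m(R_\infty)\cong M/p^m$. Moreover, $M_n/p^m$ lies in the image of $\Pi_{n',1}(R_\infty)$, for some $n'$ depending only on $F$, $n$ and $m$.*

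*Proof.* Apply Proposition 4.3.1(1) with $r=1$ and $\epsilon=1/2$. The element $p^{1/2}$ belongs to an orthonormal basis of $\mathcal O_C$. Taking its coordinate gives the last assertion. In particular, $\kappa$ is surjective modulo $p^m$.

Now consider the maps
$$\mathcal P_r/p^m\longrightarrow(V\otimes\Pi/p^m)\hat\otimes W_r\xrightarrow{\ \kappa\ }(V\otimes M/p^m)\hat\otimes W_r .$$
They commute with $\mathsf F$, with $\mathsf R$, and with the semilinear action of each element of $\Gamma$. Their composite is an almost isomorphism. So each $x\in V\otimes M/p^m$ lifts uniquely to $(\mathcal P_r/p^m)_*$, and these lifts are compatible with $\mathsf F$ and $\mathsf R$.

By Lemma 2.1.1, the images of the lifts in the middle term come from a unique element $s(x)\in V\otimes\Pi/p^m$. We obtain $R_\infty[\Gamma]$-linear maps
$$s:V\otimes M/p^m\to V\otimes\Pi/p^m,$$
compatible in $m$. After tensoring with $W_r$, the map $s\circ\kappa$ is the identity on the image of $\mathcal P_r$.

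Let a subscript $\eta$ denote localization at the prime $(\varpi)$ of $S_\infty$. The module $\hat\Pi_\eta=\varprojlim_m\Pi_\eta/p^m$ has no $p$-torsion. It is therefore torsion-free over the discrete valuation ring $S_{\infty,\eta}$. The non-scalar part of $s$ is a map
$$(\mathrm{ad}^0V)_\Gamma\otimes M\to\hat\Pi_\eta .$$
It vanishes on good elements, so it vanishes identically by Lemma 4.3.2. Thus $s=1\otimes s_0$ after localization, for some $s_0:M_\eta/p^m\to\Pi_\eta/p^m$.

Let $\Pi'$ be the kernel of $s_0\kappa-1:\Pi\to\Pi_\eta/p^m$. By exactness of $-\hat\otimes W_r$, we have $\mathcal P_r\subset(V\otimes\Pi')\hat\otimes W_r$ for all $r$. The minimality in Definition 2.4.1 gives $\Pi'=\Pi$. So $\kappa$ is injective on $\Pi_\eta/p^m$.

The module $M/p^m$ is flat over $S_\infty/p^m$, so it embeds in its localization at $\eta$. Hence the kernel of $\Pi/p^m\to M/p^m$ consists exactly of the elements that vanish at $\eta$. Each $R_{\infty,n}$ is finite over $S_\infty$ and of the same dimension. So these are the elements discarded in Definition 2.4.1. ∎

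## 5. Applications

### 5.1. Local–Global Compatibility

*Proof of Theorem 1.1.2.* By projectivity, $(M/p^m)^{G_n}=M_n/p^m$. Invariants under $G_n$ commute with flat base change. So part (1) follows from Theorem 4.3.3.

For part (2), the action of $R_\infty$ on $M/(y,z)=\varinjlim_nM_n(\varnothing)$ factors through $R_{\bar\rho}$. Therefore
$$\varinjlim_nM_n(\varnothing)/p^m=(M/p^m)\otimes_{R_\infty}R_{\bar\rho}=f^*\mathcal Q_m .$$
Now tensor with $V_{\bar\rho}$. ∎

*Proof of Corollary 1.1.3.* The left side is $\operatorname{Hom}_{R_\infty}(\mathbf F,M/(\varpi,y,z))$. The sequence $(y,z)$ is regular on $M/\varpi$, so this equals $\operatorname{Ext}^{s+3}_{R_\infty/\varpi}(\mathbf F,M/\varpi)$. We have $M/\varpi=(\mathcal Q_1(R)/\varpi)\otimes_RR_\infty$. Removing the $s-d$ variables $x_i$ lowers the degree to $d+3$. ∎

### 5.2. The Sheaf on the Emerton–Gee Stack

Fix one totally real field $F$ with $F\otimes\mathbf Q_p=K$. All our constructions commute with enlarging $\mathcal O$.

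**Lemma 5.2.1.** *Every semisimple $\bar r\in\mathcal X(\bar{\mathbf F}_p)$ is the restriction of a representation $\bar\rho$ of $G_F$ that satisfies Assumption 1.0.1.*

*Proof.* Choose distinct primes $\ell,\ell'\ne p$ that split completely in $F$, with $\ell\not\equiv1\pmod p$. Choose a CM quadratic extension $F'/F$ such that:

- $p$ is inert if $\bar r$ is irreducible, and split otherwise;
- $\ell$ splits completely;
- exactly one place above $\ell'$ is inert, and the others split.

The last condition makes $G_{\mathbf Q}$ act transitively on the CM types of $F'$.

Prescribe characters at the places of $F'$ above $p$ that induce $\bar r$. Prescribe unramified characters at the places above $\ell$, with values to be specified below. By Chevalley's theorem on $S$-units [Che], these extend to a character $\chi$ of $G_{F'}$. We may take $\chi$ unramified away from $p$ and finitely many primes that are split over $F$ and have distinct residue characteristics.

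Put $\bar\rho=\operatorname{Ind}\chi$. It is modular, by theta series, and it satisfies (3). Choose the values above $\ell$ so that the ratios at conjugate places have large order, and so that the $2^d$ products over CM types are distinct. The first choice gives (1) and (4). By the second, $\bar V$ restricts to a sum of distinct characters that $G_{\mathbf Q}$ permutes transitively. This gives (2). ∎

*Proof of Theorem 1.1.1.* Every nonempty closed substack of $\mathcal X_{\rm red}$ contains a closed point, which is semisimple. So a union of coherent sheaves vanishes as soon as it vanishes on the lifting rings of all semisimple $\bar r$. Inclusions and exactness can be tested in the same way.

At each such $\bar r$, Lemma 5.2.1 and Theorem 4.3.3 identify $\mathcal Q_m$ with $M/p^m$, after the faithfully flat extension $R\to R_\infty$. This proves that $\mathcal Q_m$ is flat over $\mathcal O/p^m$, and that $\mathcal Q_{m+1}/p^m=\mathcal Q_m$.

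The integer $n'$ in Theorem 4.3.3 does not depend on $\bar r$, because $F$ is fixed. So over all of $\mathcal X$, the sheaf $\mathcal Q_m^{G_n}$ lies in the image of the coherent sheaf $\Pi_{n',1}$ of Proposition 2.4.2. Hence it is coherent. The group $G$ acts on the system of invariants under all small open subgroups, with their trace maps. This proves (1).

For large $n$, the pullback of $\mathfrak A(\sigma)$ to $R_\infty$ is $(M_n\otimes\sigma)^{G_0}$. By projectivity, this is exact in $\sigma$, and it is a successive extension of finite free $S_\infty/\varpi$-modules. The Cohen–Macaulay locus is open, and it contains every closed point. Coherence follows from (1). This proves (2).

Finally, the pullback of $\varprojlim_m\mathfrak A(\sigma^\circ/p^m)$ to $R_\infty$ is finite free over $S_\infty$. It is patched from the torsion-free cohomology groups of the local system attached to $\sigma^\circ$. By local–global compatibility at $p$ [Kis08], the ring $R_\infty$ acts on it through the corresponding potentially crystalline quotient. That quotient has the same dimension as $S_\infty$. Testing at closed points as above proves (3). ∎
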